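\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumerate}
\usepackage[round]{natbib}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\def\hat{\widehat}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\gap}{\mathrm{gap}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\G}{\mathcal{G}}

\begin{document}
\title{The price of an exact test: conditioning on the margins of a contingency table can require exponentially many observations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
When the chi-squared approximation in a contingency table cannot be trusted, the standard remedy is to condition on the margins. For independence this gives a permutation test, which controls the size exactly and can attain optimal rates. We show that, beyond independence, the same remedy can destroy the power of a test. There is a $3\times k\times k$ table, at a fixed positive total variation distance from the model of no three-way interaction, against which no conditional, similar or unbiased test has power above its level until the sample size reaches $\exp(k^{1-o(1)})$. The exponent is sharp. By contrast, the $G$-test with a crude unconditional critical value is valid and needs only $O(k^2)$ observations. More generally, we prove a dichotomy for hierarchical log-linear models with $k$ levels per variable: conditional tests need polynomially many observations if the model is decomposable, and at least $\exp(k^{1-o(1)})$ if it is not. The proof constructs, by gap amplification over the real numbers, a sparse system of linear equations that is solvable modulo a huge integer but is far from having even an approximate real solution.
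\end{abstract}

\section{Introduction}

Log-linear models are the usual language for describing association between categorical variables. Suppose, for instance, that each of $n$ patients is classified by age group $i$, diagnosis $j$ and hospital $l$, and write $p_{ijl}$ for the probability of cell $(i,j,l)$. We may wish to know whether the association between diagnosis and hospital is the same in every age group. This is the hypothesis of \emph{no three-way interaction} \citep{Bartlett1935}, under which
\begin{equation}
\label{Eq:NoThree}
p_{ijl}=f_{ij}\,g_{jl}\,h_{il}
\end{equation}
for some arrays $f$, $g$ and $h$. Like independence, it is commonly tested with Pearson's statistic, or with
\[
G=2\sum_x o_x\log\frac{o_x}{e_x},
\]
where $o_x$ and $e_x$ are the observed and fitted counts in cell $x$.

The chi-squared approximation to these statistics is unreliable when some counts are small \citep{Kreiner1987,Haberman1988}. \citet{BS2021} show that it can fail for $2\times2$ tables at arbitrarily large sample sizes. They recommend the USP test of independence, which has two ingredients: an unbiased estimator of a measure of dependence, and a critical value obtained by permutation. The second ingredient guarantees the size at every $n$, and it costs nothing in the rate at which dependence can be detected \citep{BKS2021}. Similar conclusions have been reached for two-sample testing \citep{KBW2022} and for conditional independence \citep{KNBW2023}.

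Permutation has a counterpart for every log-linear model. Under the null hypothesis, all data sets with the same sufficient margins are equally likely, so we may compare the observed statistic with its distribution over those data sets. These \emph{exact conditional tests} go back to Fisher; see \citet{Agresti1992} for a survey and for the long debate about them. Since \citet{DS1998}, a large literature has studied how to carry them out. Much less is known about their power. In a fixed regular model, conditional and unconditional calibration agree asymptotically \citep[e.g.][]{Lockhart2012}, but this says little about the large, sparse tables for which exact tests are intended.

The purpose of this paper is to determine when exact conditioning is affordable. Our conclusions are as follows.
\begin{enumerate}
\item For the model~\eqref{Eq:NoThree} in a $3\times k\times k$ table, the best conditional test needs $\exp(k^{1+o(1)})$ observations to detect all alternatives at a small, fixed distance. An unconditional test needs $O(k^2)$.
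\item Among hierarchical models, the decomposable ones are precisely those for which conditional tests need only polynomially many observations.
\item The obstruction applies to every similar test, every unbiased test, and every unbiased estimator of a quantity that vanishes on the model. Thus neither ingredient of the USP test extends to any non-decomposable model at polynomial sample sizes.
\end{enumerate}

The closest earlier results concern Markov bases, the sets of moves that connect tables with equal margins. Decomposable models have bases of degree two \citep{Dobra2003}, and this characterises them among graphical models \citep{GMS2006}. \citet{DO2006} proved that Markov bases for $3\times J\times K$ tables can be arbitrarily complicated, and \citet{BO2009} gave an exponential lower bound on the related Graver complexity. We borrow from De Loera and Onn the idea of encoding linear equations in a table with three rows. These results show that large moves are needed to connect \emph{some} tables. They leave open whether small moves suffice to expose every \emph{substantial} departure from the model, which is what matters for power. It is also known that conditioning can be degenerate in models with continuous covariates \citep[e.g.][]{BJ2022}. The models here have none, and their sufficient statistics are ordinary marginal counts. We are not aware of an earlier superpolynomial separation between conditional and unconditional tests of such models.

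Our main tool comes from theoretical computer science. We adapt the gap amplification argument of \citet{Dinur2007}, together with the linearity test of \citet{BLR1993}, to real unknowns and to equations that hold only approximately. Approximate linearity testing is studied by \citet{EKR2001}, and related hardness results for real linear equations are due to \citet{GR2009} and \citet{KM2013}. We need properties that differ from theirs, so we give a complete proof.

\section{The power of conditional tests}
\label{Sec:Main}

Consider $d$ categorical variables, and let $\mathcal{X}$ be the set of the $N$ cells of their table. A \emph{hierarchical model} is specified by a family $\G$ of subsets of $\{1,\ldots,d\}$, called generators, whose union is $\{1,\ldots,d\}$. The model $\M$ is the closure of the set of probability tables of the form
\[
q(x)=\prod_{F\in\G}f_F(x_F),\qquad f_F>0,
\]
where $x_F$ denotes the coordinates of $x$ in $F$. Its \emph{interaction graph} joins two variables if they lie in a common generator. The model is \emph{decomposable} if this graph has no chordless cycle of length four or more and each of its cliques lies in a generator. Independence and conditional independence are decomposable, while~\eqref{Eq:NoThree} is not. We measure departure from the model by
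\[
\dist(p,\M)=\inf_{q\in\M}\sum_{x}|p(x)-q(x)|,
\]
which is twice the total variation distance.

We observe independent cells $X_1,\ldots,X_n$ with distribution $p$. Their \emph{margins} are the tables of counts for the sets of variables $F\in\G$. A \emph{fibre} is the set of all sequences in $\mathcal{X}^n$ with given margins. If $p\in\M$, then the data are uniformly distributed on their fibre, given their margins. A \emph{conditional test} of level $\alpha$ is a function $\phi:\mathcal{X}^n\to[0,1]$, giving the probability of rejection, whose average over every fibre is at most $\alpha$. This covers every choice of statistic, and also the valid Monte Carlo procedures of \citet{BC1989}. The \emph{conditional $G$-test} rejects when at most a proportion $\alpha$ of the sequences in the observed fibre have a value of $G$ at least as large as the observed one.

We say that $p$ is \emph{undetectable at sample size $n$} if any two sequences in the same fibre of $\mathcal{X}^n$ have the same probability under $p$. The conditional distribution of the data is then exactly the null one, so every conditional test of level $\alpha$ has power at most $\alpha$ against $p$. The following is our main result.

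\begin{thm}
\label{Thm:Main}
There are universal constants $\epsilon_0,C,k_0>0$ such that the following hold for $k\geq k_0$, with
\[
n_k=\exp\bigl(k\,e^{-C\sqrt{\log k}\,\log\log k}\bigr).
\]
\begin{enumerate}[(a)]
\item For the model of no three-way interaction in a $3\times k\times k$ table, there is a table $p$ with $\dist(p,\M)\geq\epsilon_0$ that is undetectable at every sample size $n\leq n_k$.
\item For every non-decomposable hierarchical model on $d$ variables with $k$ levels each, there is a table $p$ with $\dist(p,\M)\geq4^{-d}\epsilon_0$ that is undetectable at every sample size $n\leq n_k$.
\end{enumerate}
\end{thm}

The non-zero probabilities in $p$ take only two values, one twice the other. Exact zeros are not essential: if we mix $p$ with the uniform table, giving the latter weight $n_k^{-2}$, then the power of any test at any $n\leq n_k$ changes by at most $1/n_k$.

Recall that a test is \emph{similar} if its rejection probability equals $\alpha$ throughout $\M$. It is \emph{unbiased} if this probability is at most $\alpha$ on $\M$ and at least $\alpha$ elsewhere.

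\begin{cor}
\label{Cor:Similar}
Let $p$ be either of the tables in Theorem~\ref{Thm:Main}, and let $n\leq n_k$. Every statistic that has mean zero under all $q\in\M$ has mean zero under $p$. In particular, every similar or unbiased test of level $\alpha$ has power exactly $\alpha$ against $p$.
\end{cor}

The measure of dependence used by \citet{BS2021} vanishes exactly under independence and can be estimated without bias from four observations. By Corollary~\ref{Cor:Similar}, an analogous measure for a non-decomposable model would require more than $n_k$ observations. This remains so even if the measure need only be non-zero at tables a fixed distance from the model.

Our second theorem shows that the failure is due to conditioning, and gives the complementary upper bounds. Let $D$ be the total number of entries in the margins.

\begin{thm}
\label{Thm:Upper}
Let $\alpha,\beta\in(0,1)$ and $\epsilon\in(0,1]$. There is $C>0$, depending only on $\alpha$ and $\beta$, such that the following hold for every hierarchical model.
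\begin{enumerate}[(a)]
\item The test that rejects when $G>2N/\alpha$ has level $\alpha$ for all $n$. It has power at least $1-\beta$ whenever $\dist(p,\M)\geq\epsilon$ and $n\geq CN/\epsilon^2$.
\item The conditional $G$-test has power at least $1-\beta$ whenever $\dist(p,\M)\geq\epsilon$ and $n\geq C\Gamma\epsilon^{-2}\log(2\Gamma/\epsilon)$, where we may take
\[
\Gamma=\begin{cases}
dN&\text{for a decomposable model,}\\
N^2&\text{for the model~\eqref{Eq:NoThree} in a $2\times k\times k$ table,}\\
N^22^{6k}&\text{for the model~\eqref{Eq:NoThree} in a $3\times k\times k$ table,}\\
N^2|\G|^{D/2}&\text{in general.}
\end{cases}
\]
\end{enumerate}
\end{thm}

Now fix $\alpha+\beta<1$. Let $n_{\mathrm{cond}}$ be the smallest $n$ at which some conditional test of level $\alpha$ has power at least $1-\beta$ against every $p$ with $\dist(p,\M)\geq\epsilon$. Combining the two theorems gives the results announced in the introduction.

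\begin{cor}
\label{Cor:Dichotomy}
Let $k\to\infty$ with $\epsilon$ fixed.
\begin{enumerate}[(a)]
\item For no three-way interaction in a $3\times k\times k$ table, and $0<\epsilon\leq\epsilon_0$, we have $\log n_{\mathrm{cond}}=k^{1+o(1)}$. An unconditional test attains the same level and power with $O(k^2)$ observations.
\item Fix $\G$, let $s$ be the size of its largest generator, give every variable $k$ levels, and let $0<\epsilon\leq4^{-d}\epsilon_0$. If the model is decomposable, then $n_{\mathrm{cond}}=O(k^d\log k)$. Otherwise, $k^{1-o(1)}\leq\log n_{\mathrm{cond}}=O(k^s)$.
\end{enumerate}
\end{cor}

Notice that both tests in Theorem~\ref{Thm:Upper} use the same statistic. Under the table in Theorem~\ref{Thm:Main}, $G$ grows in proportion to $n$, so the evidence against the model is overwhelming. However, it is just as large for a typical data set with the same margins. All of the evidence lies in the margins, and a conditional test discards it.

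\section{Constructing an undetectable table}

\subsection{Systems of equations}

By a \emph{system} $\Sigma$ we mean a finite list of equations, with repetitions allowed, each of the form
\begin{equation}
\label{Eq:Form}
z_1-z_2+z_3-z_4=b.
\end{equation}
Here $z_1,\ldots,z_4$ are unknowns, not necessarily distinct, and $b\in\{0,1\}$. When $b=1$ we require $z_3$ and $z_4$ to be the same unknown, so that the equation reads $z_1-z_2=1$. We write $|\Sigma|$ for the length of the list.

Given real values for the unknowns, the \emph{residual} of an equation is the absolute difference between its two sides. For a \emph{tolerance} $\tau>0$, let $\gap_\tau(\Sigma)$ be the minimum, over all real values of the unknowns, of the proportion of equations whose residual exceeds $\tau$. We say that $\Sigma$ is \emph{solvable modulo $M$} if some integer values make every equation hold modulo $M$.

\subsection{From equations to tables}

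\begin{prop}
\label{Prop:Embed}
Let $\Sigma$ be solvable modulo $M$, and let $k\geq10|\Sigma|$. For the model~\eqref{Eq:NoThree}, there is a $3\times k\times k$ table $p$ that is undetectable at every sample size $n<M$ and satisfies $\dist(p,\M)\geq\gap_{1/20}(\Sigma)/25000$.
\end{prop}

\begin{proof}
We call the levels of the three variables rows, columns and layers. The columns come in three classes. Each unknown $z$ appearing in $\Sigma$ has a column $z'$ of class 1 and a column $z''$ of class 2. Each equation $e$ has a column $y_e$ of class 3, and there is one further column $y_0$ of class 3. An equation $e$ of the form~\eqref{Eq:Form} has four layers, each of which uses one column from each class:
\begin{equation}
\label{Eq:Layers}
(z_1',z_2'',y_e),\qquad(z_4',z_3'',y_e),\qquad(z_2',z_2'',y_0),\qquad(z_3',z_3'',y_0).
\end{equation}
Put $b_l=b$ for the first of these layers $l$, and $b_l=0$ for the other three. A layer $l$ with columns $(j_1,j_2,j_3)$ receives the weights in Table~\ref{Tab:Layer}, and all other cells have weight zero. At most $10|\Sigma|$ columns and $4|\Sigma|$ layers are used. The weights $w$ have total $W\leq25|\Sigma|$, and we set $p=w/W$.

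\begin{table}[htbp]
\centering
\begin{tabular}{|l|ccc|}\hline
&$j_1$&$j_2$&$j_3$\\\hline
Row 1&$2^{b_l}$&0&1\\
Row 2&1&1&0\\
Row 3&0&1&1\\\hline
\end{tabular}
\caption{\label{Tab:Layer}The weights in a layer $l$ with columns $(j_1,j_2,j_3)$.}
\end{table}

To bound the distance, let $q$ be any positive array of the form~\eqref{Eq:NoThree}. For a column $j$ of class $i$, put $\varphi(j)=\log_2(f_{ij}/f_{i+1,j})$, with rows numbered modulo 3. Then
\[
\Lambda_l(q):=\log_2\frac{q_{1j_1l}\,q_{2j_2l}\,q_{3j_3l}}{q_{2j_1l}\,q_{3j_2l}\,q_{1j_3l}}=\varphi(j_1)+\varphi(j_2)+\varphi(j_3),
\]
whereas $\Lambda_l(w)=b_l$. Add these quantities over the layers~\eqref{Eq:Layers}, with signs $+,-,-,+$. The result is $\varphi(z_1')-\varphi(z_2')+\varphi(z_3')-\varphi(z_4')$ for $q$, and $b$ for $w$. Suppose that $|q-w|\leq10^{-3}$ in all 24 cells involved. Then $|\log_2(q/w)|\leq1/600$ in each of them, so $e$ has residual at most $24/600<1/20$ under the assignment $z\mapsto\varphi(z')$. Different equations have different layers, so $\|q-w\|_1\geq10^{-3}|\Sigma|\,\gap_{1/20}(\Sigma)$. Dividing by $W$ proves the bound.

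Now take two sequences of length $n<M$ with the same two-way margins, and suppose that the first has positive probability. A cell $(i,j,l)$ has positive weight exactly when layer $l$ uses column $j$ and this column has class $i$ or $i-1$. Both conditions can be read from the margins, so the second sequence also has positive probability. The difference of the two tables of counts has zero margins. Within a layer $l$, it therefore equals some integer $c_l$ on the diagonal of Table~\ref{Tab:Layer} and $-c_l$ on the other three occupied cells. The row-by-column margin then shows that $\sum_{l:\,l\text{ uses }j}c_l=0$ for every column $j$.

Take a solution of $\Sigma$ modulo $M$, and put $\psi(z')=z$, $\psi(z'')=-z$, $\psi(y_e)=z_3-z_4$ and $\psi(y_0)=0$. Every layer satisfies $\psi(j_1)+\psi(j_2)+\psi(j_3)\equiv b_l$, and so
\[
\sum_lc_lb_l\equiv\sum_j\psi(j)\sum_{l:\,l\text{ uses }j}c_l=0\pmod M.
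\]
The left-hand side is the difference between the numbers of observations that the two sequences place in cells of weight 2. Its absolute value is at most $n<M$, so it is zero. The two sequences therefore have equal probability.
\end{proof}

\subsection{A first example, and what it lacks}

Consider the chain of equations
\begin{equation}
\label{Eq:Chain}
x_0=1,\qquad x_i+x_i=x_{i+1}\quad(0\leq i<r),\qquad x_r=0.
\end{equation}
To put it in the form~\eqref{Eq:Form}, introduce an unknown $z_0$ to act as the origin, and write an \emph{addition} $x+y=z$ as $x-z+y-z_0=0$. The first and last equations become $x_0-z_0=1$ and $x_r-z_0+z_0-z_0=0$. Residuals do not change when all unknowns are translated, so we may always assume that $z_0=0$.

The chain is solvable modulo $2^r$. Over the real numbers, at least one of its $r+2$ equations has residual greater than $1/20$. Proposition~\ref{Prop:Embed} thus gives a table with $k$ of order $r$ that is undetectable for $n<2^r$. However, it only guarantees a distance of order $1/r$ from the model, because the contradiction disappears when a single equation is dropped. We need a contradiction that survives the loss of a fixed proportion of the equations, and errors of a fixed size in all the others.

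\begin{prop}
\label{Prop:Robust}
There are universal constants $c_0,C_0>0$ such that, for every integer $m\geq2$, some system $\Sigma$ is solvable modulo $2^{2^{m^2}}$ and satisfies
\[
|\Sigma|\leq2^{m^2+C_0m\log m}\qquad\text{and}\qquad\gap_{1/20}(\Sigma)\geq c_0.
\]
\end{prop}

The proof has three steps. In Section~\ref{Sec:Weak}, we protect the chain with an error-correcting code, which makes the gap only slightly small while keeping the length nearly linear in the number of doublings. In Section~\ref{Sec:Amplify}, we double the gap repeatedly, at some cost in the tolerance. In Section~\ref{Sec:Restore}, we restore the tolerance to $1/20$.

\section{Conclusion}

Conditioning on the margins guarantees the size of a test of any log-linear model. For decomposable models, this guarantee is compatible with good power at polynomial sample sizes. For every other hierarchical model, there are substantial departures that no conditional test can see until the sample size is exponentially large. A better statistic or a better sampling algorithm cannot help. There is, though, a simple safeguard. If we run a conditional test at level $\alpha/2$, and also reject when $G>4N/\alpha$, then the level is still $\alpha$ and the power guarantee of Theorem~\ref{Thm:Upper}(a) applies.

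Our lower bound concerns the worst case. The tables that we construct are sparse and highly structured, the constant $\epsilon_0$ is very small, and we do not claim that such tables are common in applications. It would be valuable to know how much power conditioning loses for typical sparse tables. We have also determined the exponent only for $3\times k\times k$ tables; for $k\times k\times k$ tables, our bounds place $\log n_{\mathrm{cond}}$ between $k^{1-o(1)}$ and $O(k^2)$.

\section{Appendix}

\subsection{A fault-tolerant chain}
\label{Sec:Weak}

The idea of this subsection is to apply unreliable copies of a linear device to the coordinates of a codeword. It is familiar from fault-tolerant computation \citep[e.g.][]{Spielman1996}.

\begin{lemma}
\label{Lem:Weak}
For every integer $m\geq1$, some system $\Sigma$ is solvable modulo $2^{2^{m^2}}$ and satisfies $|\Sigma|\leq2^{m^2+4m+4}$ and $\gap_{1/4}(\Sigma)\geq2^{-4m-4}$.
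\end{lemma}

\begin{proof}
Put $g=2^m$, $M_j=2^{g^j}$ and $\kappa_j=2^{5g^2j}$, and call an equation \emph{violated} if its residual exceeds $1/4$. For $j=0,\ldots,m$, we construct a list $\Pi_j$ of additions, with an input unknown $x$ and an output unknown $y$, such that:
\begin{enumerate}[(i)]
\item for every integer $x$, there is an exact integer solution with $y=M_jx$;
\item if fewer than $g^j$ additions are violated, then $|y-M_jx|\leq\kappa_jM_j$;
\item $|\Pi_j|/g^j+8g^3\leq2^j(1+8g^3)$.
\end{enumerate}
For $\Pi_0$, take the single addition $x+x=y$.

Given $\Pi_j$, write $M=M_j$ and $\kappa=\kappa_j$. Introduce unknowns $u_0,\ldots,u_g$, where $u_0$ is the new input and $u_g$ is the new output. For $i=1,\ldots,2g$, Horner's rule computes each of
\[
\sum_{l=0}^{g-1}i^lu_l\qquad\text{and}\qquad\sum_{l=0}^{g-1}i^lu_{l+1}
\]
by at most $2g^2$ additions, each of which defines a new unknown. Call the two final unknowns $X_i$ and $Y_i$, and make them the input and output of a fresh copy of $\Pi_j$. The list $\Pi_{j+1}$ consists of these $2g$ copies, together with $g^{j+1}$ repetitions of each of the at most $8g^3$ new additions. Thus $|\Pi_{j+1}|/g^{j+1}\leq2|\Pi_j|/g^j+8g^3$, which gives (iii). Taking $u_l=M^lu_0$ makes $Y_i=MX_i$, and this gives (i) because $M^g=M_{j+1}$.

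For (ii), suppose that fewer than $g^{j+1}$ additions are violated. Then none of the new additions is violated. The error after $a$ successive additions is at most $2^a-1$, so $X_i$ and $Y_i$ are within $E=2^{2g^2}$ of the sums displayed above. Moreover, fewer than $g$ of the copies contain $g^j$ or more violations, so $|Y_i-MX_i|\leq\kappa M$ for at least $g$ values of $i$. At these values, the polynomial
\[
R(t)=\sum_{l=0}^{g-1}(u_{l+1}-Mu_l)t^l
\]
satisfies $|R(i)|\leq(\kappa+2E)M\leq3E\kappa M$. Each Lagrange basis polynomial for $g$ distinct integers in $[1,2g]$ has coefficients bounded by $(2g+1)^{g-1}\leq E/g$. Hence $|u_{l+1}-Mu_l|\leq3E^2\kappa M$ for every $l$. It follows that
\[
|u_g-M^gu_0|\leq3E^2\kappa M\sum_{l=0}^{g-1}M^l\leq6E^2\kappa M^g\leq\kappa_{j+1}M_{j+1},
\]
as required.

Finally, put $r=5g^2m+2$. Add to $\Pi_m$ the equations $x_0=1$, $x_i+x_i=x_{i+1}$ for $0\leq i<r$, and $y=0$, each repeated $g^m$ times. Here $x_r$ and $y$ are the input and output of $\Pi_m$. By (i), the resulting system is solvable modulo $M_m=2^{2^{m^2}}$. By (iii), its length is at most $g^m(g+8g^4+r+2)\leq16g^{m+4}$. Suppose that fewer than $g^m$ of its equations were violated. Then $x_0\geq3/4$ and $x_{i+1}-1/4\geq2(x_i-1/4)$, so $x_r\geq2^{r-1}=2\kappa_m$. By (ii), we would have $y\geq\kappa_mM_m$, contradicting $|y|\leq1/4$. The gap is therefore at least $1/(16g^4)$.
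\end{proof}

\subsection{Testing linearity}

The next lemma is an approximate version of the self-correction argument of \citet{BLR1993}. We write $\Delta_hf(u)=f(u+h)-f(u)$, and $e_i$ for the $i$th standard basis vector.

\begin{lemma}
\label{Lem:Linear}
Let $a$ and $K$ be positive integers, let $L=100K$, and let $U$ and $V$ be independent and uniform on $\{1,\ldots,L\}^a$. Suppose that $f:\{-L,\ldots,3L\}^a\to\mathbb{R}$ and $s>0$ satisfy
\begin{equation}
\label{Eq:BLR}
P\bigl(|f(U+V)-f(U)+f(0)-f(V)|>s\bigr)\leq1/100.
\end{equation}
Then there are numbers $\gamma(h)$, for $h\in\mathbb{Z}^a$ with $\|h\|_1\leq K$, such that, with $\xi_i=\gamma(e_i)$,
\[
P\bigl(|\Delta_hf(U)-\gamma(h)|>2s\bigr)\leq1/25\qquad\text{and}\qquad|\gamma(h)-\xi^\top h|\leq6s\|h\|_1.
\]
\end{lemma}

\begin{proof}
The total variation distance between $U+h$ and $U$ is at most $1/100$. Hence the event in~\eqref{Eq:BLR} has probability at most $2/100$ when $(U,V)$ is replaced by either $(U+h,V)$ or $(U,V+h)$. Subtracting the two expressions shows that $P(|\Delta_hf(U)-\Delta_hf(V)|>2s)\leq1/25$. The same bound holds for some fixed value $v$ of $V$, and we set $\gamma(h)=\Delta_hf(v)$. Note that $\gamma(0)=0$.

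Suppose that $h$ and $h+e_i$ both have norm at most $K$. In the identity
\[
\Delta_{h+e_i}f(U)=\Delta_hf(U+e_i)+\Delta_{e_i}f(U),
\]
all three terms lie within $2s$ of the corresponding values of $\gamma$ with probability at least $87/100$. Thus $|\gamma(h+e_i)-\gamma(h)-\xi_i|\leq6s$. Summing along a shortest lattice path from $0$ to $h$ completes the proof.
\end{proof}

\subsection{Gap amplification over the real numbers}
\label{Sec:Amplify}

\begin{lemma}
\label{Lem:Amplify}
There are universal constants $c_1\in(0,1)$ and $C_1\geq2$ with the following property. For every system $\Sigma$, there is a system $\Sigma'$ with $|\Sigma'|\leq C_1|\Sigma|$ that is solvable modulo $M$ whenever $\Sigma$ is, and that satisfies
\[
\gap_s(\Sigma')\geq\min\{2\,\gap_\tau(\Sigma),c_1\}\qquad\text{whenever }0<s\leq\frac{\tau}{C_1\log(2|\Sigma|)}.
\]
\end{lemma}

The proof follows the plan of \citet{Dinur2007}, with walks of random length as in \citet{RS2007}. Their plurality votes have no meaning for real values, and we use quantiles in their place.

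We require one standard fact about expander graphs \citep[e.g.][]{Dinur2007,HLW2006}. There exist $d_0\in\mathbb{N}$ and $\lambda_0<1$ such that every finite set carries a $d_0$-regular multigraph, possibly with loops, whose transition matrix has norm at most $\lambda_0$ on the vectors that sum to zero. We regard a graph as a collection of directed edges, each paired with its reverse. In such an expander, a set $A$ containing at most half of the vertices has at least $\eta d_0|A|$ outgoing edges to its complement, where $\eta=(1-\lambda_0)/2$.

\begin{proof}
Let $S=|\Sigma|$, and let $t$ be a positive integer to be chosen at the end.

\emph{The graph.} Its vertices are the $S$ equations of $\Sigma$. Equation $v$ has right-hand side $b_v$ and four \emph{slots} $(v,1),\ldots,(v,4)$, each occupied by an unknown. For each unknown, place an expander on the set of slots that it occupies. Each edge between slots gives an edge between their equations, which we call a \emph{link} and label with the two slots. Then add an expander on all $S$ vertices, whose edges are not links. The resulting graph is $5d_0$-regular. Its transition matrix $T$ is symmetric and has norm at most $\lambda=(4+\lambda_0)/5$ on the vectors that sum to zero.

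Let $B(w)$ be the set of vertices within distance $17t$ of $w$. Put $a=1+4(5d_0+1)^{17t}$, $K=2a$ and $L=100K$. For each vertex $w$, label one coordinate of $\mathbb{Z}^a$ by $*$, and label further coordinates by the slots of the equations in $B(w)$. Any remaining coordinates are unused.

\emph{The new system.} Its unknowns are $f_w(u)$, for vertices $w$ and $u\in\{-L,\ldots,3L\}^a$. We describe a random equation. Let $(v_j)_{-16t\leq j\leq17t}$ be a stationary random walk on the graph, and call its edge from $v_{j-1}$ to $v_j$ \emph{step $j$}. Let $A$ and $A'$ be uniform on $\{0,\ldots,16t-1\}$, and put $w=v_{-A}$ and $w'=v_{t+A'}$. Let $U$ and $V$ be uniform on $\{1,\ldots,L\}^a$. All choices are independent. With probability $1/4$ each, output one of the following.
\begin{enumerate}[(E1)]
\item $f_w(U+V)-f_w(U)+f_w(0)-f_w(V)=0$.
\item $\Delta_{e_*}f_w(U)=1$.
\item $\Delta_hf_w(U)=0$, where $h$ is the sum of $e_{(v,1)}-e_{(v,2)}+e_{(v,3)}-e_{(v,4)}-b_ve_*$ over $v$ in a uniformly random subset of $B(w)$.
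\item $\Delta_hf_w(U)-\Delta_{h'}f_{w'}(V)=0$. Here we take a uniformly random subset of those steps among $1,\ldots,t$ that are links. Then $h$ is the sum of the basis vectors of their initial slots, in the coordinates of $w$, and $h'$ is the corresponding sum for their final slots, in the coordinates of $w'$.
\end{enumerate}
Each of these has the form~\eqref{Eq:Form}, and $\|h\|_1,\|h'\|_1\leq K$. The choices can be generated from a uniform seed in a set of size $C(t)S$, where $C(t)$ depends only on $t$. We let $\Sigma'$ list one equation for each seed.

Given a solution of $\Sigma$ modulo $M$, take $f_w$ to be the linear function with coefficient 1 at $*$, with the value of the occupying unknown at each slot, and with coefficient zero elsewhere. This solves $\Sigma'$ modulo $M$.

\emph{Decoding each $f_w$.} Now fix real values for the new unknowns. Say that an equation \emph{fails} if its residual exceeds $s$, and let $\rho$ be the proportion that fail. Call a vertex $w$ \emph{good} if, given $w$, each of (E1), (E2) and (E3) fails with probability at most $1/100$. At most a proportion $400\rho$ of the vertices are not good. For good $w$, Lemma~\ref{Lem:Linear} gives a vector $\xi^w$ such that
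\begin{equation}
\label{Eq:Decode}
P\bigl(|\Delta_hf_w(U)-h^\top\xi^w|>8Ks\bigr)\leq1/25\qquad\text{whenever }\|h\|_1\leq K.
\end{equation}

We use the following observation twice. If one of finitely many real numbers exceeds $2x$ in absolute value, then the sum of a uniformly random subset of them exceeds $x$ in absolute value with probability at least $1/2$. Indeed, of two subsets that differ only in that number, at least one has this property.

By (E2) and~\eqref{Eq:Decode}, we have $|\xi^w_*-1|\leq9Ks$. By (E3) and~\eqref{Eq:Decode}, the random vector $h$ in (E3) has $|h^\top\xi^w|>9Ks$ with probability at most $1/20$. By the observation, each of its possible summands has inner product at most $18Ks$ in absolute value with $\xi^w$. Consequently,
\begin{equation}
\label{Eq:Opinion}
\bigl|\xi^w_{(v,1)}-\xi^w_{(v,2)}+\xi^w_{(v,3)}-\xi^w_{(v,4)}-b_v\bigr|\leq27Ks\qquad\text{for all }v\in B(w).
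\end{equation}
For a vertex $w$ that is not good, choose any vector $\xi^w$ satisfying~\eqref{Eq:Opinion}.

\emph{Decoding each slot.} Fix $v$. Let $w$ be the end of a random walk from $v$ whose length is uniform on $\{0,\ldots,16t-1\}$, and consider the random vector $Y=(\xi^w_{(v,i)})_{i=1}^4$. For each $i$, the values $y$ of $Y$ with $P(Y_i\geq y_i)<1/8$ have total probability less than $1/8$, and likewise for the lower tail. By a union bound, some possible value $(\sigma_{(v,i)})_{i=1}^4$ of $Y$ satisfies
\begin{equation}
\label{Eq:Quantile}
P(Y_i\geq\sigma_{(v,i)})\geq1/8\quad\text{and}\quad P(Y_i\leq\sigma_{(v,i)})\geq1/8\qquad\text{for }i=1,\ldots,4.
\end{equation}
These four numbers satisfy equation $v$ to within $27Ks$, by~\eqref{Eq:Opinion}. Let $\mathcal{F}$ be the set of links whose two slots have values of $\sigma$ that differ by more than $40Ks$. This set is closed under reversal. Let $\delta=|\mathcal{F}|/(5d_0S)$ be its proportion among all edges.

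\emph{A lower bound on $\delta$.} Give each unknown $z$ of $\Sigma$ a median of the values of $\sigma$ at its slots. Let $\mathcal{F}_z$ be the set of links in $\mathcal{F}$ between those slots. Let $A_j$ be the set of those slots at which $\sigma$ exceeds the median by more than $40Ksj$. For $j\geq1$, an edge leaving $A_j$ in the expander for $z$ either ends in $A_{j-1}\setminus A_j$ or belongs to $\mathcal{F}_z$. Hence
\[
\eta d_0|A_j|\leq d_0(|A_{j-1}|-|A_j|)+|\mathcal{F}_z|.
\]
Iterating this with $J=\lceil\log(8S)/\log(1+\eta)\rceil$ gives
\[
|A_J|\leq4S(1+\eta)^{-J}+\frac{|\mathcal{F}_z|}{\eta d_0}\leq\frac12+\frac{|\mathcal{F}_z|}{\eta d_0}.
\]
Since $|A_J|$ is an integer, it is at most $2|\mathcal{F}_z|/(\eta d_0)$. The same argument applies below the median. So at most $4|\mathcal{F}|/(\eta d_0)=20\delta S/\eta$ slots in all have $\sigma$ further than $40KsJ$ from their median. An equation with no such slot has residual at most $27Ks+160KsJ\leq200KsJ$. Provided that $s\leq\tau/(200KJ)$, we conclude that
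\begin{equation}
\label{Eq:Delta}
\delta\geq\eta\,\gap_\tau(\Sigma)/20.
\end{equation}

\emph{A lower bound on $\rho$.} Return to the walk that defines $\Sigma'$. Let $Z$ count the steps $j\in\{1,\ldots,t\}$ that lie in $\mathcal{F}$ and for which $\xi^w$ at the initial slot differs by more than $40Ks$ from $\xi^{w'}$ at the final slot. Given step $j$, the vertices $w$ and $w'$ are the ends of independent walks from $v_{j-1}$ and $v_j$, of lengths $A+j-1$ and $A'+t-j$. Each length is within total variation distance $1/16$ of the uniform distribution on $\{0,\ldots,16t-1\}$.

Suppose that step $j$ lies in $\mathcal{F}$, with the larger value of $\sigma$ at its initial slot, say. By~\eqref{Eq:Quantile}, with probability at least $(1/16)^2$ we have both $\xi^w\geq\sigma$ at the initial slot and $\xi^{w'}\leq\sigma$ at the final slot. The step is then counted by $Z$. Therefore $EZ\geq t\delta/256$.

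Let $\chi(v)$ be the proportion of the edges out of $v$ that lie in $\mathcal{F}$. This function takes values in $[0,1]$ and has mean $\delta$. With inner products taken under the uniform distribution, steps $j$ and $j+l$ both lie in $\mathcal{F}$ with probability $\langle\chi,T^{l-1}\chi\rangle\leq\delta^2+\lambda^{l-1}\delta$. It follows that $EZ^2\leq t\delta\{1+2/(1-\lambda)\}+t^2\delta^2$. By the Cauchy--Schwarz inequality,
\[
P(Z>0)\geq c\min(t\delta,1),
\]
where $c\in(0,1)$ does not depend on $t$.

Suppose that $Z>0$ and that $w$ and $w'$ are both good. By the observation above, the random subset in (E4) gives $|h^\top\xi^w-h'^\top\xi^{w'}|>20Ks$ with probability at least $1/2$. By~\eqref{Eq:Decode}, (E4) then fails with probability at least $1/2-2/25>2/5$. As $w$ and $w'$ are each uniform, we obtain $\rho\geq\{P(Z>0)-800\rho\}/10$. Together with~\eqref{Eq:Delta}, this gives
\[
\rho\geq\frac{c}{810}\min\Bigl\{\frac{t\eta}{20}\,\gap_\tau(\Sigma),1\Bigr\}.
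\]
Take $c_1=c/810$ and $t=\lceil40/(c_1\eta)\rceil$. Then $K$ and $C(t)$ are universal constants, and $J$ is at most a universal multiple of $\log(2S)$. The lemma follows.
\end{proof}

\subsection{Proof of Proposition~\ref{Prop:Robust}}
\label{Sec:Restore}

In this subsection, $C$ denotes a universal constant whose value may change. Start with the system in Lemma~\ref{Lem:Weak}, and apply Lemma~\ref{Lem:Amplify} a total of $4m+4$ times. Every system along the way has length at most $2^{m^2+Cm}$, so each application divides the tolerance by at most $Cm^2$. We obtain a system $\Sigma$, solvable modulo $2^{2^{m^2}}$, with
\[
|\Sigma|\leq2^{m^2+Cm}\qquad\text{and}\qquad\gap_\tau(\Sigma)\geq c_1\quad\text{for some }\tau\in[2^{-Cm\log m},1].
\]

It remains to restore the tolerance. Put $K=\lceil2/\tau\rceil$ and $L=100K$. Add unknowns $f(u)$ for $u\in\{-L,\ldots,3L\}$, and let $U$ and $V$ be independent and uniform on $\{1,\ldots,L\}$. The final system consists of the following three families, in equal proportions:
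\begin{enumerate}[(i)]
\item $f(U+V)-f(U)+f(0)-f(V)=0$;
\item $\Delta_1f(U)=1$;
\item a uniformly random equation of $\Sigma$, left unchanged if its right-hand side is zero, and changed from $z_1-z_2=1$ to $z_1-z_2-\Delta_Kf(U)=0$ otherwise.
\end{enumerate}
Its length is $3L^2|\Sigma|\leq2^{m^2+Cm\log m}$. To solve it modulo $2^{2^{m^2}}$, multiply a solution of $\Sigma$ by $K$ and take $f(u)=u$.

Fix real values for the unknowns, and let $s=1/20$. If more than $1/100$ of family (i) or of family (ii) has residual greater than $s$, then so does more than $1/300$ of the whole system. Otherwise, Lemma~\ref{Lem:Linear} applies with $a=1$, and family (ii) gives $\gamma(1)\geq1-3s$. Hence $y:=\gamma(K)\geq K(1-9s)\geq1/\tau$.

Divide the values of the old unknowns by $y$. At least a proportion $c_1$ of the equations of $\Sigma$ then have residual greater than $\tau$. Equivalently, at the original values and with each right-hand side $b$ replaced by $by$, these equations have residual greater than $\tau y\geq1$. Since $|\Delta_Kf(U)-y|\leq2s$ with probability at least $24/25$, each of them yields an equation in (iii) with residual greater than $s$ with at least this probability. The gap at tolerance $1/20$ is therefore at least $c_0=\min(1/300,8c_1/25)$. \qed

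\subsection{Proof of Theorem~\ref{Thm:Main}}

(a) Let $m$ be the largest integer with $10\cdot2^{m^2+C_0m\log m}\leq k$. For large $k$, we have $2\leq m\leq\sqrt{\log_2k}$. Maximality gives $2^{m^2}\geq k\,2^{-C'm\log m}$ for a universal $C'$, so $2^{2^{m^2}}>n_k$ for a suitable choice of $C$. Propositions~\ref{Prop:Embed} and~\ref{Prop:Robust} now give the result, with $\epsilon_0=c_0/25000$.

(b) Let $w$ be the array of weights from part (a), regarded as a $k\times k\times k$ array by adding empty rows. A non-decomposable model falls into at least one of two cases. In each, we hold every variable that is not mentioned at its first level. Since the margins determine all one-way counts, this restriction is shared by every sequence in a fibre that has positive probability.

Suppose first that the interaction graph has a chordless cycle $1,2,\ldots,r$ with $r\geq4$. Give weight $w_{x_1x_2x_3}$ to the cells with $x_3=x_4=\cdots=x_r$, and weight zero to all others. Each generator meets the cycle in at most two adjacent vertices. On these cells, every positive member of $\M$ therefore has the form~\eqref{Eq:NoThree} in $(x_1,x_2,x_3)$, and the distance bound in Proposition~\ref{Prop:Embed} applies unchanged. The margins along the edges of the cycle force $x_3=\cdots=x_r$ throughout the fibre, and they fix all three two-way margins of $(x_1,x_2,x_3)$. So the proof of undetectability also applies.

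Suppose instead that some clique lies in no generator, and choose a minimal such clique $F$. It has at least three elements, so we may write $F=\{1,2,3\}\cup F'$, where $|F'|=r\geq0$. Every proper subset of $F$ lies in a generator. For $\zeta\in\{1,2\}^{F'}$, give the slice $x_{F'}=\zeta$ the weights $w$ if $\zeta=(1,\ldots,1)$, and the weights $\min(w,1)$ otherwise. All other cells have weight zero. The margins fix the three two-way margins within each slice. By the proof of Proposition~\ref{Prop:Embed}, they therefore fix the support and, for $n\leq n_k$, the number of observations in cells of weight 2. This proves undetectability.

For the distance, let $q$ be a positive multiple of a positive member of $\M$, and put
\[
\tilde q_{ijl}=\prod_{\zeta}q(i,j,l,\zeta)^{\pm1},
\]
where the exponent is $+1$ if $\zeta$ has an even number of coordinates equal to 2, and $-1$ otherwise. Each factor of $q$ omits some variable in $F$, and those that omit a variable in $F'$ cancel. Thus $\tilde q$ has the form~\eqref{Eq:NoThree}. The same operation applied to the non-zero weights returns $w$. If $q$ is within $2^{-r}10^{-3}$ of the weights in all $24\cdot2^r$ cells belonging to an equation, then $|\log_2(\tilde q/w)|\leq1/600$ in the corresponding 24 cells. The total weight is at most $25\cdot2^r|\Sigma|$. The argument of Proposition~\ref{Prop:Embed} now gives a distance of at least $4^{-r}\epsilon_0\geq4^{-d}\epsilon_0$. \qed

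\subsection{Proof of Corollary~\ref{Cor:Similar}}

This is the classical completeness argument \citep[][Chapter~4]{LR2005}. Suppose that a statistic has mean zero throughout $\M$, and let $\Psi(t)$ be its sum over the fibre with margins $t\in\mathbb{Z}^D$. Taking the values of $\log f_F$ to be the coordinates of $\theta$, we find that $\sum_t\Psi(t)e^{\theta^\top t}=0$ for all $\theta\in\mathbb{R}^D$. Distinct exponential functions are linearly independent, so every $\Psi(t)$ is zero. Under $p$, the probability of a sequence is constant on each fibre, so the statistic has mean zero under $p$ as well.

For a similar test $\phi$, apply this to $\phi-\alpha$. An unbiased test is similar, because its power function is continuous and $\M$ has empty interior in the probability simplex. \qed

\subsection{Proof of Theorem~\ref{Thm:Upper}}

Let $\hat p=o/n$ be the table of observed proportions, and let $H$ denote entropy. The likelihood has a unique maximiser $\hat q$ over the closed model $\M$, and $\hat q$ is the only member of $\M$ with the same margins as $\hat p$ \citep[][Chapter~4]{Lauritzen1996}. The fitted counts are $n\hat q$, and
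\[
G=2n\min_{q\in\M}\mathrm{KL}(\hat p,q)=2n\{H(\hat q)-H(\hat p)\},
\]
where $\mathrm{KL}$ is the Kullback--Leibler divergence. We have $E\|\hat p-p\|_1\leq\sqrt{N/n}$. By Markov's and Pinsker's inequalities,
\begin{equation}
\label{Eq:GLarge}
P(G\geq n\epsilon^2/4)\geq1-\beta\qquad\text{if }\dist(p,\M)\geq\epsilon\text{ and }n\geq4N/(\beta\epsilon)^2.
\end{equation}

(a) If $p\in\M$, then $G\leq2n\sum_{x:p(x)>0}\{\hat p(x)-p(x)\}^2/p(x)$, and this has expectation at most $2(N-1)$. The level follows from Markov's inequality, and the power follows from~\eqref{Eq:GLarge}.

(b) We use the standard bounds
\begin{equation}
\label{Eq:Types}
(en)^{-r}e^{\nu H(o/\nu)}\leq\frac{\nu!}{o_1!\cdots o_r!}\leq e^{\nu H(o/\nu)},
\end{equation}
valid for non-negative integers $o_1,\ldots,o_r$ with sum $\nu\in\{1,\ldots,n\}$ \citep[][Chapter~11]{CT2006}. We will show that the observed fibre contains at least $(en)^{-3\Gamma}e^{nH(\hat q)}$ sequences. There are at most $(en)^N$ tables of counts, and those in the fibre share the same $\hat q$. By~\eqref{Eq:Types}, at most $(en)^Ne^{nH(\hat p)}$ sequences in the fibre have a value of $G$ at least as large as the observed one. The conditional p-value is then at most $(en)^{4\Gamma}e^{-G/2}$, and the result follows from~\eqref{Eq:GLarge}.

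For a decomposable model, list the maximal cliques as $F_1,\ldots,F_r$, where $r\leq d$, in such a way that each $S_j=F_j\cap(F_1\cup\cdots\cup F_{j-1})$ lies in an earlier clique, with $S_1=\emptyset$. We can build each sequence in the fibre by filling in the variables of $F_j\setminus S_j$ in turn, separately within each cell of $S_j$. The size of the fibre is thus a product of multinomial coefficients, with at most $dN$ categories in total. By~\eqref{Eq:Types}, it is at least
\[
(en)^{-dN}\exp\Bigl[n\sum_{j=1}^r\{H(\hat p_{F_j})-H(\hat p_{S_j})\}\Bigr],
\]
where the subscripts denote marginal distributions. The sum equals $H(\hat q)$, because $\hat q=\prod_j\hat p_{F_j}/\hat p_{S_j}$ \citep[][Chapter~4]{Lauritzen1996}.

In the other cases, we use the rounding argument of \citet{CGST1986}. Let $\mathbf{A}$ be the $D\times N$ matrix that maps a table to its margins. A \emph{circuit} is a non-zero integer vector in the kernel of $\mathbf{A}$, with minimal support and coprime entries. Let $\kappa\geq1$ bound the absolute entries of all circuits. Every real vector in the kernel is a non-negative combination of at most $N$ circuits whose signs agree with its own. Write $n\hat q-o=\sum_ic_iu_i$ in this way, and put $o'=o+\sum_i\lfloor c_i\rfloor u_i$.

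Each entry of $o'$ lies between those of $o$ and $n\hat q$, and is within $N\kappa$ of the latter. So $o'$ is a table of counts with the observed margins. For $x,y\in[0,n]$, we have $|x\log x-y\log y|\leq(|x-y|+1)\log(en)$. Hence $nH(o'/n)\geq nH(\hat q)-N(N\kappa+1)\log(en)$. By~\eqref{Eq:Types}, the claim holds with $\Gamma=N^2\kappa$.

It remains to bound $\kappa$. In a $2\times k\times k$ table, the second row of a kernel vector is minus the first, and the first is a $k\times k$ array with zero margins. The circuits are then alternating cycles, so $\kappa=1$. In general, Cramer's rule bounds $\kappa$ by the largest absolute minor of $\mathbf{A}$. Each column of $\mathbf{A}$ contains $|\G|$ ones, so Hadamard's inequality gives $\kappa\leq|\G|^{D/2}$.

For a $3\times k\times k$ table, take a non-singular square submatrix of $\mathbf{A}$. For each of its rows that corresponds to an entry $(j,l)$ of the margin for the last two variables, choose a column with a one in that row, and subtract it from the other such columns. Expanding the determinant along these rows leaves a matrix of order at most $6k$. Each of its columns has at most four non-zero entries, all equal to $\pm1$. Hadamard's inequality now gives $\kappa\leq2^{6k}$. \qed

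\end{document}
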